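# Collapse and expansion near the catenoid for the hyperbolic vanishing mean curvature equation outside symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** The catenoid is a stationary solution of the hyperbolic vanishing mean curvature equation with one unstable mode. It is known to be asymptotically stable under a codimension one set of perturbations. We determine the fate of generic small perturbations of the three-dimensional catenoid, without symmetry assumptions. If the unstable mode narrows the neck, the solution becomes singular in finite time. If it widens the neck, the solution is smooth for all future times and converges, up to a direction-dependent translation, to an explicit Lorentz-invariant expanding catenoid. For compactly supported perturbations of size $\epsilon$, the two behaviours are separated by a layer of thickness at most $\exp(-\epsilon^{-\delta})$. We also prove that the expanding catenoid is nonlinearly stable in every dimension $n\ge2$.

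## 1. Introduction

The catenoid, extended trivially in time, solves the *hyperbolic vanishing mean curvature* (HVMC) equation in Minkowski space. Its linearization has one exponentially growing mode. Donninger–Krieger–Szeftel–Wong [DKSW] showed, under symmetry, that this mode is the only obstruction to asymptotic stability. Lührmann–Oh–Shahshahani [LOS] removed the symmetry assumption in dimensions $n\ge5$. The cases $n=3$ and $n=4$ were then treated by Oh–Shahshahani [OS] and Tang [T].

These theorems concern a codimension one set of data. A generic perturbation leaves every small neighbourhood of the catenoid, and its fate is a large data problem for a quasilinear wave equation. We solve this problem for $n=3$, without symmetry assumptions.

### 1.1. The Hyperbolic Vanishing Mean Curvature Equation

Write points of Minkowski space as $(t,x,z)\in\mathbb R\times\mathbb R^n\times\mathbb R$, and let $r=|x|$. A *solution* is a smooth timelike immersed hypersurface $\Phi$ satisfying
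$$\Box_g\Phi=0,\tag{1.1}$$
where $g$ is the induced metric. The data we consider have a maximal smooth solution $\mathcal M$, defined for $0\le t<t_{\max}$; see Section 2.2.

### 1.2. The Catenoid and the Expanding Catenoid

For $n=3$, the catenoid $\underline{\mathcal C}\subset\mathbb R^4$ is the hypersurface of revolution with $dz/d\rho=r^{-2}$. Here $\rho$ is signed arclength from the neck $\{r=1,\ z=0\}$. Its ends approach the hyperplanes $z=\pm S$, where $S=\int_1^\infty(r^4-1)^{-1/2}dr$.

We write solutions near $\mathcal C=\mathbb R\times\underline{\mathcal C}$ as normal graphs of a function $\psi$, with the normal pointing away from the axis. The linearized equation is $\partial_t^2\psi=\underline H\psi$, where $\underline H=\Delta_{\underline{\mathcal C}}+6r^{-6}$. By [TZ], $\underline H$ has a simple eigenvalue $\mu^2>0$, and it is nonpositive on the orthogonal complement of the eigenfunction $\varphi$. We take $\mu>0$, $\varphi>0$ and $\|\varphi\|_{L^2}=1$. The *unstable component* of $\vec\psi=(\psi,\partial_t\psi)$ is
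$$a(\vec\psi)=\tfrac12\langle\psi+\mu^{-1}\partial_t\psi,\varphi\rangle .$$

For any $n\ge2$, set $f(\chi)=(\cosh n\chi)^{1/n}$ and $Z(\chi)=\int_0^\chi f^{1-n}$. The *expanding catenoid* is
$$\mathcal B=\{(f(\chi)Y,\,Z(\chi)):\ \chi\in\mathbb R,\ Y\in dS^n\},\qquad dS^n=\{|x|^2-t^2=1\}.$$
Its metric is $f^2(d\chi^2+g_{dS})$ and its unit normal is $\nu=(f^{-n}Y,-\tanh n\chi)$. Its principal curvatures are $f^{-n-1}$, with multiplicity $n$, and $-nf^{-n-1}$. Hence it solves (1.1). It consists of two sheets joined along a neck of radius $\sqrt{1+t^2}$.

For $n=3$ we put $\lambda=S/Z(\infty)$, so that $\lambda\mathcal B$ has the same asymptotic hyperplanes as $\mathcal C$.

### 1.3. First Statement of the Main Result

**Theorem 1.1.** *Let $n=3$, and let $\vec\psi_0$ be a smooth compactly supported pair of functions on $\underline{\mathcal C}$. For all sufficiently small $\epsilon>0$, the solution with data $\epsilon\vec\psi_0$ behaves as follows.*

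1. *If $a(\vec\psi_0)<0$, it becomes singular in finite time.*
2. *If $a(\vec\psi_0)>0$, it is smooth for all $t\ge0$. Its neck opens at asymptotically the speed of light, and in every direction it converges to a translate of $\lambda\mathcal B$.*

Theorem 1.3 below is a stronger and more precise version. Three comments are in order.

**1.** Neither outcome is perturbative around $\mathcal C$. The proof follows the solution through a regime in which it is close to neither $\mathcal C$ nor $\lambda\mathcal B$.

**2.** The translation is allowed to depend on the direction because $\mathcal B$ has cosmological horizons: different directions eventually stop communicating.

**3.** The singularity is forced by a loss of timelike character near the neck. We do not exclude an earlier singularity elsewhere, and we do not describe the singular set.

### 1.4. Overall Scheme and Main Difficulties

The proof has four parts.

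1. *Ejection.* A solution that leaves a small neighbourhood of $\mathcal C$ does so along one of the two branches $\mathcal U^\pm$ of its unstable manifold. These branches are rotationally symmetric.
2. *Monotonicity.* For symmetric solutions with $n=3$, the normal velocity and two curvature quantities satisfy a linear system that preserves signs. This gives global control of both branches.
3. *Collapse.* The neck of $\mathcal U^-$ closes at the speed of light. We show that all nearby solutions become singular.
4. *Expansion.* The branch $\mathcal U^+$ converges to $\lambda\mathcal B$, and $\mathcal B$ is nonlinearly stable.

Outside symmetry, each of the last two parts has a basic difficulty.

- *Degeneration at the pinch.* The equation loses hyperbolicity, and a perturbed neck need not shrink to a point. We prove a top order estimate that blows up at a rate independent of the order. Interpolation then keeps the low order norms bounded.
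- *Infinitely many growing modes.* The linearization around $\mathcal B$ has one growing mode for each direction. We localize to regions of horizon size, where this mode is a translation, and remove it at a sequence of times.

### 1.5. Second Statement of the Main Result

On $dS^n\cap\{t+x^n>0\}$ use the coordinates $(\tau,\xi)\in\mathbb R\times\mathbb R^{n-1}$ defined by
$$Y^0+Y^n=e^\tau,\qquad (Y^1,\dots,Y^{n-1})=e^\tau\xi .$$
In these coordinates $g_{dS}=-d\tau^2+e^{2\tau}|d\xi|^2$. Let
$$\mathcal S=\{|\tau|\le1,\ |\xi|\le20,\ \chi\in\mathbb R\}\subset\mathcal B .$$
For $\omega\in\mathbb S^{n-1}$, let $\mathcal S_\omega$ be the image of $\mathcal S$ under a rotation taking $e_n$ to $\omega$. Let $\Lambda_{\omega,\tau}$ be the boost that multiplies $t\pm x\cdot\omega$ by $e^{\mp\tau}$. It preserves $\mathcal B$.

**Definition 1.2.** A future global solution $\mathcal M$ is *asymptotic to* $\mathcal B$ if there is a constant $C$ with the following properties.

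- On $\mathcal M$ we have $r\ge t-C$.
- For each $\omega$ there is $c(\omega)\in\{z=0\}$ such that, for $\tau\ge C$, the hypersurface $\Lambda_{\omega,\tau}(\mathcal M-c(\omega))$ contains a normal graph over $\mathcal S_\omega$ of $C^2$ norm at most $Ce^{-\tau/48}$.

It is asymptotic to $\lambda\mathcal B$ if $\lambda^{-1}\mathcal M$ is asymptotic to $\mathcal B$.

Write $|\vec\psi|_k=\|\psi\|_{H^k}+\|\partial_t\psi\|_{H^{k-1}}$.

**Theorem 1.3.** *Let $n=3$. There are $N\in\mathbb N$ and $\delta,C>0$ with the following property. Fix $R>0$ and a smooth pair $\vec e$, supported in $\{|\rho|\le R\}$, with $a(\vec e)>0$. Let $\mathcal X$ be the set of smooth data supported in $\{|\rho|\le R\}$ with $|\vec\psi_0|_N\le\epsilon$. If $\epsilon$ is sufficiently small, there is a partition $\mathcal X=\mathcal X^-\cup\mathcal X^0\cup\mathcal X^+$ such that:*

*(i) Data in $\mathcal X^-$ have $t_{\max}<\infty$.*

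*(ii) Data in $\mathcal X^+$ have $t_{\max}=\infty$, and the solution is asymptotic to $\lambda\mathcal B$.*

*(iii) If $\pm a(\vec\psi_0)\ge C\epsilon^{3/2}$, then $\vec\psi_0\in\mathcal X^\pm$. On every line $\{\vec\psi_0+b\vec e\}\cap\mathcal X$ there is $b_*$ such that the data lie in $\mathcal X^-$ for $b<b_*$, and in $\mathcal X^+$ for $b>b_*+\exp(-\epsilon^{-\delta})$.*

Theorem 1.1 follows at once. Data in $\mathcal X$ whose solutions converge to a catenoid, such as those constructed in [OS], must lie in the layer $\mathcal X^0$. We do not prove that they are the only exceptional data.

**Theorem 1.4.** *Let $n\ge2$. Consider smooth perturbations of the data of $\mathcal B$ at $t=0$, supported in a fixed compact set. If the perturbation is small in a sufficiently high Sobolev norm, then the solution is future global and asymptotic to $\mathcal B$.*

### 1.6. Further Discussions

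*Prior work on the HVMC equation.* Hyperplanes are stable by [Br, L]. Krieger–Lindblad [KL] raised the question of singularity formation for generic perturbations of the catenoid. Singularities of strings and of symmetric solutions are studied in [NT, W2, BMP, CL]. The solution $\mathcal B$ is not new. It is the Lorentzian continuation of the $(n+1)$-dimensional catenoid, which appears in the theory of brane–antibrane annihilation [CM].

*Related problems.* Theorem 1.3 is a quasilinear counterpart of the results of Duyckaerts–Merle [DM] and Nakanishi–Schlag [NS] near unstable ground states, and our ejection argument follows their pattern. The closest precedent for Theorem 1.4 is Wong's stability theorem for expanding hypersurfaces of constant mean curvature [W1]. Convergence up to direction-dependent translations appears there, with a different proof. Gautam [G] studies semilinear waves on Witten's bubble, a gravitational analogue of $\mathcal B$.

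*Borrowed tools.* Section 6 uses the fluid formulation of Bordemann–Hoppe [BH] and Alinhac's good unknown [A]. We took the idea of allowing high norms to blow up at an order-independent rate from work on Big Bang stability [FRS]. The two-norm iteration in Section 7 is of Nash–Moser type.

### 1.7. Outline of the Paper

Section 2 collects preliminaries. Section 3 states four propositions and deduces the theorems. Section 4 treats ejection, and Section 5 the monotonicity of the two branches. Section 6 proves collapse. Section 7 proves stability of $\mathcal B$, and Section 8 proves that $\mathcal U^+$ converges to $\lambda\mathcal B$.

## 2. Preliminaries

### 2.1. Notation and Conventions

We write $F\lesssim G$ for $F\le CG$, and $F\approx G$ if also $G\lesssim F$. Unless stated otherwise, $n=3$. Since solutions are immersions, "$\mathcal M$ contains $\mathcal M'$" means that $\mathcal M'$ factors through $\mathcal M$. We use the Sobolev, interpolation and Moser inequalities without comment.

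On $\mathcal B$ we also use the global time $\sigma$, defined by $Y=(\sinh\sigma,\ \omega\cosh\sigma)$. For functions on $\mathcal S$, or on $\mathcal S_\omega$, set
$$\|\phi\|_k=\sup_{j\in\mathbb Z}e^{|j|/4}\|\phi\|_{H^k(\mathcal S\cap\{|\chi-j|\le1\})}.$$
An *$\eta$-patch* is a solution that is the normal graph over $\mathcal S$, or over $\mathcal S_\omega$, of a function $\phi$ with
$$\|\phi\|_0\le\eta,\qquad\|\phi\|_{N_+}\le\eta^{-K}.$$
The constants $K$ and $N_+$ depend only on $n$ and are fixed in Section 7.3. The *core* of a patch is its part over $\{0\le\tau\le1,\ |\xi|\le1\}$.

### 2.2. Local Existence

A timelike hypersurface is locally a graph over its tangent plane, and (1.1) is then a quasilinear wave equation. The standard local theory ([AC], [KL], [H, Chapter 6]) gives the following facts.

**(L1)** Data that agree with those of $\mathcal C$ or $\mathcal B$ outside a compact set have a maximal solution $\mathcal M$. It is unique up to diffeomorphism and properly immersed in $\{0\le t<t_{\max}\}$. If $t_{\max}<\infty$, then on some bounded region either the normal speed is not bounded away from $1$, or the Euclidean second fundamental form is unbounded in $C^n$.

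**(L2)** Suppose another solution lies in the domain of dependence of a spacelike hypersurface on which it has the same Cauchy data as $\mathcal M$. Then its part in $\{t<t_{\max}\}$ is contained in $\mathcal M$. Compact parts of a domain of dependence depend continuously on the data in high Sobolev norms.

**(L3)** Suppose that at time $t_0$ an end is a graph $z=\pm S+w$, with $|(r\partial_x)^j(w,r\partial_tw)|\le C_0/r$ for $j\le k+3$. Let $\varkappa<1$. Then the solution exists as a graph over $\{r\ge r_0,\ 0\le t-t_0\le\varkappa r\}$, and $|(r\partial_{t,x})^jw|\lesssim1/r$ there for $j\le k$. The radius $r_0$ and the implicit constant depend only on $C_0$, $k$ and $\varkappa$.

For (L3), rescale an annulus $r\approx2^i$ to unit size. The data become $O(4^{-i})$, and the small data local theory applies.

## 3. Main Propositions and the Proof of Theorem 1.3

**Proposition 3.1 (Ejection).** *There are two solutions $\mathcal U^\pm$, defined for very negative $t$ and invariant under rotations and under $z\mapsto-z$. For some $c>0$ and every $j$, their graph functions satisfy*
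$$|\partial^j(\psi^\pm\mp e^{\mu t}\varphi)|\lesssim_j e^{2\mu t-c|\rho|}\qquad\text{as }t\to-\infty.\tag{3.1}$$
*Given $k$, there are $N$, $\delta$, times $t_0^\pm$, and a partition of $\mathcal X$ satisfying Theorem 1.3(iii), with the following property. Every solution with data in $\mathcal X^\pm$ exists up to a time $t_{\rm ex}$ at which*
$$\big|\langle\rho\rangle^k\big(\vec\psi(t_{\rm ex})-\vec\psi^\pm(t_0^\pm)\big)\big|_k=o(1)\quad\text{as }\epsilon\to0,\tag{3.2}$$
*uniformly in the data.*

**Proposition 3.2 (Collapse).** *There is $k$ such that, for any time $t_0^-$ as above, all smooth compactly supported data sufficiently close to $\vec\psi^-(t_0^-)$ in $|\cdot|_k$ have $t_{\max}<\infty$.*

**Proposition 3.3 (Stability).** *Let $n\ge2$. There is $\eta_0>0$ with the following property. Take data as in (L1), possibly translated and dilated. Suppose they are the past boundary of a properly immersed solution that ends with a normal graph over $\{|\sigma-\tau_0|\le2\}\subset\mathcal B$, where $\tau_0\ge5$. Suppose that, for some $\eta\le\eta_0$ and every $\omega$, the image of this graph under $\Lambda_{\omega,\tau_0}$ is an $\eta$-patch over $\mathcal S_\omega$. Then $t_{\max}=\infty$, and $\mathcal M$ is asymptotic to $\mathcal B$.*

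**Proposition 3.4 (Expansion).** *The solution $\mathcal U^+$ is global. After a time translation and dilation by $\lambda^{-1}$, it ends with the normal graph of a function $\phi^+$ over $\{\sigma\ge\sigma_0\}\subset\mathcal B$. For all large $\tau$ and all $\omega$, the image of this graph under $\Lambda_{\omega,\tau}$ satisfies, over $\mathcal S_\omega$,*
$$\|\phi^+\|_0\le\tfrac12e^{-\tau/30},\qquad\|\phi^+\|_{N_+}\le\tfrac12e^{K\tau/30}.$$

*Proof of Theorem 1.3.* Apply Proposition 3.1 with $k\ge N_++10$, and with $k$ at least as large as in Proposition 3.2. This gives (iii). Part (i) follows from (3.2) and Proposition 3.2.

For (ii), translate and dilate as in Proposition 3.4. Fix $\tau_0$ large, so that in particular $\eta=e^{-\tau_0/30}\le\eta_0$. Consider the part of $\mathcal U^+$ between the slice corresponding to $t_0^+$ and $\{\sigma=\tau_0+3\}$. It is the union of a compact set and two regions of the type in (L3).

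By (3.2), (L2) and (L3), for small $\epsilon$ the perturbed solution exists throughout the corresponding region. It is therefore the normal graph of a function $\phi$ over $\{|\sigma-\tau_0|\le2\}$. As $\epsilon\to0$, we have $\phi\to\phi^+$ in $H^{N_+}$ on compact sets. By (L3), the boxes with $|j|\ge J$ contribute $O(e^{-3J/4})$ to $\|\phi-\phi^+\|_{N_+}$, uniformly in $\epsilon$. Hence $\|\phi-\phi^+\|_{N_+}\to0$ on each patch, uniformly in $\omega$, and Proposition 3.3 applies. ∎

*Proof of Theorem 1.4.* By (L2) and finite speed of propagation, Proposition 3.3 applies with $\tau_0=5$ and $\eta=\eta_0$. ∎

## 4. Ejection

For normal graphs over $\mathcal C$, equation (1.1) reads
$$\partial_t^2\psi-\underline H\psi=\mathcal Q(\psi,\partial\psi,\nabla\partial\psi).\tag{4.1}$$
Here $\mathcal Q$ vanishes to second order, is affine in its last argument, and has uniformly smooth coefficients. Let $N$ be large and odd.

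### 4.1. Difference Estimates

**Lemma 4.1.** *Let $\psi,\psi'$ solve (4.1) on $[t_0,t]$, with $m=|\vec\psi|_N+|\vec\psi'|_N$ small. Let $d=\vec\psi-\vec\psi'$. Take $k=N-2$, or $k=N$ if $\psi'=0$. Then*
$$|\partial_ta(d)-\mu a(d)|\lesssim m|d|_k,\tag{4.2}$$
$$|d(t)|_k\lesssim|a(d(t))|+\langle t-t_0\rangle|d(t_0)|_k+\int_{t_0}^t\langle t-s\rangle\, m|d|_k\,ds+\Big(\int_{t_0}^tm|d|_k^2\,ds\Big)^{1/2}.\tag{4.3}$$
*Moreover, for each $K_0$ there is $K_1$ such that the following holds if $m$ is small depending on $K_0$. If $0<|d(t_0)|_k\le K_0|a(d(t_0))|$, then*
$$|d|_k\le K_1|a(d)|,\qquad\partial_t\log|a(d)|=\mu+O(K_1m).\tag{4.4}$$

*Proof.* Pairing (4.1) with $\varphi$ gives (4.2). On the kernel of $a$, the linear flow grows at most linearly in $|\cdot|_1$. Duhamel's formula therefore bounds $|d(t)|_1$ by the first three terms in (4.3).

Let $w=\underline H^{(k-1)/2}(\psi-\psi')$. Let $E$ be the energy $\|\partial_tw\|_{L^2}^2-\langle\underline Hw,w\rangle$, with the usual quasilinear correction. Since $\underline H$ commutes with the linear equation, $|\partial_tE|\lesssim m|d|_k^2$. Elliptic regularity gives $|d|_k^2\lesssim E+C|d|_1^2$. This proves (4.3).

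For (4.4), assume $|d|_k\le K_1|a(d)|$ as a bootstrap hypothesis. By (4.2), $|a(d)|$ grows at rate at least $\mu/2$. Then (4.3) gives
$$|d|_k\le C\big(1+K_0+K_1\sup m^{1/2}\big)|a(d)|,$$
which closes the bootstrap. ∎

### 4.2. Proof of Proposition 3.1

*Step 1: The partition.* Set $\delta=1/(20N)$, $\epsilon_1=\epsilon^{3/4}$ and $t_\epsilon=\epsilon^{-2\delta}$. As long as $t\le t_\epsilon$ and $|a|\le\epsilon_1$, a bootstrap based on (4.3) gives $|\vec\psi|_N\lesssim\epsilon_1$.

Put the data in $\mathcal X^\pm$ if $|a|$ first reaches $\epsilon_1$ at a time $t_1\le t_\epsilon$, with $\pm a(t_1)>0$. Put them in $\mathcal X^0$ otherwise.

Up to that time, $|\partial_ta-\mu a|\lesssim\epsilon^{3/2}$. So if $\pm a(0)\ge C\epsilon^{3/2}$, then $a$ reaches $\pm\epsilon_1$ in time $O(\log\epsilon^{-1})$. This is the first assertion of (iii).

Next, compare two data that differ by $b\vec e$, with $b>0$. By (4.4), the unstable component of the upper solution exceeds that of the lower one by at least $a(\vec e)be^{\mu t/2}$, until one of them reaches $\pm\epsilon_1$ or $t=t_\epsilon$. This has two consequences.

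- If the upper datum lies in $\mathcal X^-$, so does the lower one.
- If the lower datum is not in $\mathcal X^-$ and the upper one is not in $\mathcal X^+$, then both lie in $\mathcal X^0$. In that case $b\lesssim e^{-\mu t_\epsilon/2}\ll\exp(-\epsilon^{-\delta})$.

These give the second assertion of (iii).

*Step 2: Exit.* Take data in $\mathcal X^\pm$, and fix a small constant $a_0$. By (4.4) with $\psi'=0$, the quantity $|a|$ reaches $a_0$ at a time $t_{\rm ex}=t_1+O(\log\epsilon^{-1})$, and
$$|\vec\psi(t)|_N\lesssim|a(t)|\approx a_0e^{\mu(t-t_{\rm ex})},\qquad t_1\le t\le t_{\rm ex}.\tag{4.5}$$

Far from the neck the potential is small. There, on shrinking exterior domains, the energy $\int(\psi_t^2+|\nabla\psi|^2+(\mu/8)^2\psi^2)$, with its quasilinear correction, grows at most like $e^{\mu t}$. To estimate $\vec\psi(t)$ on $\{|\rho|\ge\rho_0\}$, start this estimate at time $t-\min(\rho_0/4,\ t-t_1)$ and use (4.5). After interpolating with (4.5), we obtain
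$$|\vec\psi(t)|_{j,\{|\rho|\ge\rho_0\}}\lesssim e^{\mu(t-t_{\rm ex})}e^{-\mu\rho_0/16}+\epsilon_1^{1/4},\qquad j\le N/2.\tag{4.6}$$
The solution is supported in $\{|\rho|\le4t_\epsilon\}$, and $t_\epsilon^{N+1}\epsilon_1^{1/4}\to0$. Hence $\langle\rho\rangle^{N+1}\vec\psi(t_{\rm ex})$ is bounded in $|\cdot|_j$ for $j\le N/2$.

*Step 3: The limit.* Along any sequence $\epsilon\to0$, a subsequence of $\psi(t_{\rm ex}+\cdot)$ converges locally to a solution on $(-\infty,0]$. If $N\ge2k+4$, then by Step 2 the convergence at time $0$ holds in the norm of (3.2). The limit satisfies (4.5), and it satisfies (4.6) without the last term.

Duhamel's formula from $t=-\infty$ writes the limit as $c_0e^{\mu t}\varphi$, with $\pm c_0>0$, plus an integral of size $O(e^{2\mu t})$. To estimate this integral at $(t,\rho)$, split it at time $t-|\rho|/2$. The earlier part is $O(e^{2\mu t-\mu|\rho|/2})$. The later part is controlled by finite speed of propagation and (4.6). After a time translation, this gives (3.1).

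Two such limits with the same $c_0$ coincide. Indeed, $M(t)=\sup_{s\le t}e^{-2\mu s}|d(s)|_{N-2}$ is finite. Letting $t_0\to-\infty$ in (4.2) and (4.3) gives $M(t)\lesssim e^{\mu t/2}M(t)$, so $M(t)=0$ for very negative $t$.

Uniqueness shows that the limit has the stated symmetries. It also shows that the limit does not depend on $N$, up to time translation, so it is smooth. Finally, it gives (3.2), with $t_0^\pm$ the first time at which $a(\vec\psi^\pm)=\pm a_0$. ∎

By local energy estimates, the exponential decay in $|\rho|$ persists at every later fixed time.

## 5. The Unstable Manifold

### 5.1. The Symmetric Equations

A rotationally symmetric solution is generated by a surface $X=(t,r,z)$ with $\Box_gt=\Box_gz=0$ and $\Box_gr=2/r$. In null coordinates $(u,v)$ these equations are
$$X_{uv}=r^{-1}\big[(X_u\cdot X_v)e_r-r_uX_v-r_vX_u\big].\tag{5.1}$$
Write
$$X_v=t_v(1,\cos p,\sin p),\qquad X_u=t_u(1,\cos q,-\sin q),$$
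and let $L=t_v^{-1}\partial_v$ and $\underline L=t_u^{-1}\partial_u$. The $t$-component of (5.1) says that $ds=r^2(t_v\,dv-t_u\,du)$ is closed. In the coordinates $(t,s)$, equation (5.1) becomes
$$L=\partial_t+r^2\partial_s,\qquad\underline L=\partial_t-r^2\partial_s,\qquad\underline Lp=Lq=\frac{\sin p+\sin q}{r}.\tag{5.2}$$

Set $\beta=(p+q)/2$, $\theta=(p-q)/2$ and $\gamma=(r,z)$. Then
$$\gamma_t=\cos\beta\,(\cos\theta,\sin\theta),\qquad r^2\gamma_s=\sin\beta\,(-\sin\theta,\cos\theta).\tag{5.3}$$
Thus $\cos\beta$ is the normal velocity, and the hypersurface is timelike and immersed where $0<\beta<\pi$. Where $r$ is bounded above and below, the speeds $\pm r^2$ are Lipschitz by (5.3). Hence solutions of (5.2)–(5.3) continue smoothly on compact domains of dependence as long as $r$ stays away from zero.

For $\mathcal U^\pm$ we place the neck at $s=0$, and we call $\{s\ge0\}$ the *upper half*. The reflection $s\mapsto-s$ exchanges $p$ with $q$ and $L$ with $\underline L$. On $\mathcal C$ we have $p+q=\pi$ and $\sin p=r^{-2}$.

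Define
$$P=Lp+\frac{2\sin p}{r},\qquad Q=\underline Lq+\frac{2\sin q}{r},\qquad P^*=-Lp+\frac{2\sin p}{r}.$$
Both $P$ and $Q$ vanish on $\mathcal C$. Since $[\underline L,L]=r^{-1}(\cos p+\cos q)(L-\underline L)$, equation (5.2) gives
$$r\,\underline LLp=(2\cos p+\cos q)Lp-2\cos p\,\underline Lp .$$
It follows that
$$\underline LP=\frac{2\cos p+\cos q}{r}P-\frac{8}{r^2}\sin p\cos\theta\cos\beta,\qquad\partial_t\beta=\frac{P+Q}{4},\tag{5.4}$$
$$\underline LP^*=\frac{2\cos p+\cos q}{r}P^*+\frac4{r^2}\sin(q-p),\qquad L\theta=-\frac{P^*}{2}+\frac{\cos\beta\sin\theta}{r},\tag{5.5}$$
$$L(r^2\sin p)=r^2P\cos p,\qquad\underline L(r^2\sin q)=r^2Q\cos q.\tag{5.6}$$
The function $Q$ satisfies the reflection of the equation for $P$.

### 5.2. Preservation of Signs

Let $\mathcal K(t')$ be the causal past of the neck point $(t',0)$. Let $t_*$ be the supremum of the times $t'$ for which the branch extends to $\mathcal K(t')$ with
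$$0<p,q<\pi.\tag{5.7}$$
In any such cone, $|\rho|\le|t|+O(1)$ as $t\to-\infty$. So by (3.1), both $\sin p$ and $\sin q$ equal $r^{-2}+O(e^{\mu t})>0$ at early times. Hence (5.7) holds for very negative $t'$, and it is an open condition on $t'$.

**Lemma 5.1.** *On $\mathcal U^\pm$, in every cone $\mathcal K(t')$ with $t'<t_*$,*
$$\pm\cos\beta>0,\qquad\pm P<0,\qquad\pm Q<0.$$

*Proof.* The eigenvalue equation is $(r\varphi)_{\rho\rho}=(\mu^2-4r^{-6})r\varphi$, so $\varphi\approx e^{-\mu|\rho|}/r$. By (3.1),
$$\pm\cos\beta=\mu e^{\mu t}\varphi\,\big(1+O(re^{\mu(t+|\rho|)-c|\rho|})\big).$$
The error tends to zero uniformly in the cone as $t\to-\infty$. So $\pm\cos\beta>0$ at early times.

Integrate the equation for $P$ along $\underline L$ from $t=-\infty$. The integrating factor grows polynomially, while $P=O(e^{\mu t})$, so there is no boundary term. By (5.7), $\sin p\cos\theta>0$. Hence $\pm P<0$ as long as $\pm\cos\beta>0$ in the past, and likewise $\pm Q<0$. The equation for $\partial_t\beta$ then shows that $\pm\cos\beta$ increases, so it stays positive. ∎

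**Lemma 5.2.** *The branch $\mathcal U^+$ is global. It satisfies (5.7) everywhere, and $p\le q$ in the upper half.*

*Proof.* By (5.3) and Lemma 5.1, $r_t>0$, so $r\ge1$. If $t_*$ were finite, the solution would extend to $\mathcal K(t_*)$. There $p,q>0$, since they increase along characteristics by (5.2). Also $p+q\le\pi$. So (5.7) would hold, contradicting the definition of $t_*$. Since the speeds are at least $1$, the cones exhaust the $(t,s)$-plane.

Now take a point in the upper half. Its outgoing characteristic leaves the neck at a time $t'$, and its incoming characteristic reaches the neck at a time $t''\ge t'$. Since $\beta$ decreases in $t$,
$$p\le\beta(t'',0)\le\beta(t',0)\le q.\qquad∎$$

**Lemma 5.3.** *For $\mathcal U^-$ we have $t_*<\infty$, and $r(t,0)\to0$ as $t\to t_*$. The solution is smooth and timelike on the closed cone $\mathcal K(t_*)$ minus its tip. Near the tip, within this cone,*
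$$\tfrac12(t_*-t)\le r\le t_*-t,\qquad|\pi-p|+|\pi-q|\lesssim r,\qquad z_s(t,0)\gtrsim1.\tag{5.8}$$

*Proof.* At the neck, $r_t=\cos\beta$ is negative and decreasing. Hence $t_*<\infty$.

We work in the upper half. At early times $P^*=4r^{-3}+O(e^{\mu t})>0$. As long as $P^*>0$, integrating the equation for $\theta$ from the neck gives $\theta\le0$. As long as $\theta\le0$, the first equation in (5.5) keeps $P^*$ positive. Therefore
$$P^*>0,\qquad p\le q,\qquad r_s\ge0 .$$

At the neck, $\partial_t\beta=P/2\le2\sin\beta/r$. It follows that $z_s(t,0)=\sin\beta/r^2$ is nondecreasing. Since $q$ increases along $L$ from its value at the neck, $q>\pi/2$. By (5.6), $r^2\sin q$ therefore decreases along $\underline L$, and so it is bounded below by its value where the incoming characteristic meets the neck.

Suppose $r(t,0)$ had a positive limit. Then the solution would extend to $\mathcal K(t_*)$. The facts just proved would give $\sin\beta>0$ at the tip, and then $0<p\le q<\pi$ throughout the upper half. This contradicts the definition of $t_*$. So $r(t,0)\to0$. Since $|dr/dt|\le1$ along causal curves, $r\le t_*-t$ in the cone.

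Away from the tip, $r\ge r(t,0)>0$, so the solution is smooth on the closed cone. Moreover $\underline L(\pi-p)\ge-2(\pi-p)/r$. Thus $p<\pi$ there, and the solution is timelike.

Finally, $\underline Lp\ge\sin p/(t_*-t)$. Integrating gives $0\le\pi-q\le\pi-p\lesssim t_*-t$. In particular $r_t(t,0)\to-1$, which gives the lower bound on $r$. ∎

## 6. Collapse

### 6.1. Regularity at the Pinch

Let $s_*(t)=O((t_*-t)^3)$ be the half-width of $\mathcal K(t_*)$ at time $t$.

**Lemma 6.1.** *There are $t_1<t_*$ and $d>0$ such that $\mathcal U^-$ extends as a timelike solution to*
$$\Omega=\{t_1\le t<t_*,\ |s|\le s_*(t)+d(t_*-t)\}$$
*and to its causal past. In $\Omega$, all $(t,s)$-derivatives of $\gamma$ are bounded, and $z_s\gtrsim1$.*

*Proof.* In the coordinates $(t,s)$, equation (5.1) reads
$$\gamma_{tt}=(r^4\gamma_s)_s-2r^3|\gamma_s|^2e_r.\tag{6.1}$$
Let $W=\partial_s^k\gamma$ and $F_k=W_{tt}-r^4W_{ss}$. Then
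$$\underline L(LW)=\frac{\underline Lr}{r}(LW-\underline LW)+F_k,\qquad L(\underline LW)=\frac{Lr}{r}(\underline LW-LW)+F_k .$$
Let $e_k(t)$ be the supremum, over a time slice, of the absolute values of the components of $LW$ and $\underline LW$. On a domain of dependence where $Lr,\underline Lr\le0$, the first terms on the right are dissipative at an extremum. Thus $\dot e_k\le\sup|F_k|$. Also, $|W_t|+r^2|W_s|\lesssim e_k$.

*Inside the cone.* Near the tip, (5.8) gives $Lr,\underline Lr\le0$. Together with (5.3) it gives $|r_s|\lesssim1$ and $|\gamma_s|\lesssim1/r$. For $k=1$,
$$F_1=8r^3r_sW_s+(4r^3r_{ss}+12r^2r_s^2)W-(6r^2r_s|W|^2+4r^3W\cdot W_s)e_r .$$
Hence $|F_1|\lesssim1+e_1$, so $e_1$ is bounded. Integrating $W_t$ shows that $\gamma_s$ is bounded.

For $k\ge2$, induction gives $|F_k|\lesssim1+e_k+\sup|W|$. The only terms that are nonlinear in $W$ occur for $k=2$, and they are $O(r^3|\gamma_{ss}|^2)=O(e_1|W|)$. Thus all $s$-derivatives are bounded. By (6.1), so are all other derivatives. In particular $z_s\gtrsim1$ near the tip.

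*Enlarging the cone.* Let $C_1$ bound $|\gamma_s|+e_1$ near the tip. Choose $t_1$ close to $t_*$. Then choose $d$ so small that the base of $\Omega$ has a smooth timelike past, and that the bounds above hold on the base up to a factor $2$. We also require $12C_1d\le1$.

In $\Omega$, assume as a bootstrap hypothesis that $|\gamma_s|\le3C_1$ and $Lr,\underline Lr\le0$. Then $\frac14(t_*-t)\le r\le2(t_*-t)$, and the lateral boundary of $\Omega$ is spacelike. The estimate above bounds $e_1$ in terms of $C_1$. So $\gamma_s$ changes by $O(t_*-t_1)$. Since $\underline Lp=Lq=2rz_s$, the angles stay close to $\pi$. This closes the bootstrap, and the higher derivatives are bounded as before. Finally, $\sin\beta=r^2|\gamma_s|>0$. ∎

### 6.2. A Singularity Criterion outside Symmetry

Set $T=t+z+1$, and write a solution locally as a graph $(t-z)/2=\Theta(T,x)$. Let
$$v=\nabla\Theta,\qquad c=(2\Theta_T+|\nabla\Theta|^2)^{1/2}.$$
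Then $1/c=|dT(\nu)|$, where $\nu$ is the unit normal. In particular, $c$ is bounded below on compact parts of a smooth timelike hypersurface.

The area element is $c\,dT\,dx$. So (1.1) becomes the Chaplygin gas system [BH]:
$$(\partial_T+v\cdot\nabla)v=c\nabla c,\qquad(\partial_T+v\cdot\nabla)c=c\operatorname{div}v.\tag{6.2}$$

**Lemma 6.2.** *Let $|x_0|=1$ and $0<\varrho\le1/4$. There are $N_-$ and $\eta>0$ with the following property. Let $\mathcal M$ be a maximal solution, possibly translated and dilated. Suppose it contains such a graph near $\{T=0\}\times\overline B_\varrho(x_0)$, on which $t\le0$ and*
$$\big\|v+x/|x|\big\|_{H^{N_-}(B_\varrho(x_0))}+\|c\|_{H^{N_-}(B_\varrho(x_0))}\le\eta\qquad\text{at }T=0.$$
*Then $t_{\max}\le3$.*

*Proof.* Suppose $t_{\max}>3$, and write $N=N_-$.

*Step 1: Lagrangian coordinates.* Let $y(T,\xi)$ be the $x$-position along the flow of $\partial_T+v\cdot\nabla$ in $\mathcal M$, with $y(0,\xi)=\xi$. Put $F=\partial_\xi y$ and $c_0=c|_{T=0}$. We write $\partial$ for $\partial_\xi$, and a dot for the $T$-derivative at fixed $\xi$. Then $c=c_0\det F$, and (6.2) becomes
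$$\dot y=v,\qquad\dot v_i=D_ic,\qquad\dot c=D_iv_i,\qquad D_i=c\nabla_i=c_0(\operatorname{Cof}F)_{ij}\partial_j .$$

Let $\bar v=-\xi/|\xi|$ and $\bar y=\xi+T\bar v$. We work on the closed balls about $x_0$ of radius $\varrho(1-\sqrt\eta\,T)$. Consider an interval of times $T\le3/2$ on which $F$ is invertible and
$$\|(y-\bar y,\ v-\bar v,\ c)\|_{C^2}\le\sqrt\eta.\tag{6.3}$$
Since $\dot t=\frac12(1+|v|^2+c^2)\le2$, the flow stays in a compact part of $\mathcal M$.

*Step 2: A Riccati equation.* By (6.3), the matrix $F-\dot F$ has a bounded inverse. The matrix
$$G=F(F-\dot F)^{-1}=(I-\nabla v)^{-1}$$
is symmetric, positive definite and bounded in $C^1$. It satisfies
$$\dot G=-(I-G)^2+G\ddot F(F-\dot F)^{-1},\qquad\ddot F=\partial(Dc)=O(\eta).$$
Up to errors $O(\sqrt\eta)$, its eigenvalues are $1$ and $(|\xi|-T)/(|\xi|-T+1)$.

Let $\ell(T)$ be the minimum over the ball of the least eigenvalue of $G$. Then $\ell<3/5$. The boundary moves at speed $O(\sqrt\eta)$, so for almost every $T$,
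$$-2\le\dot\ell\le-\tfrac1{10},\qquad|F^{-1}|\lesssim\ell^{-1}.\tag{6.4}$$
In particular, for $g\in\{v_j,c\}$,
$$|\nabla g|\lesssim\ell^{-1},\qquad|D\nabla g|+|\partial_T\nabla g|\lesssim\ell^{-2}.\tag{6.5}$$

*Step 3: The top order estimate.* For $1\le|I|\le N$, set $W=\partial^Iy$. Define the good unknown $\hat g=\partial^Ig-W\cdot\nabla g$.

The operator $D_i$ is polynomial in $F$. Its linearization in the direction $W$ is $(D\cdot W)\nabla_i-(D_iW_j)\nabla_j$. Therefore
$$\partial^I(D_ig)=D_i\hat g+W_jD_i\nabla_jg+(D\cdot W)\nabla_ig+R_1,\qquad D\cdot W=\partial^Ic+R_2 .$$
The remainders are polynomials in derivatives of $c_0,y,g$ of order at most $N$. By (6.3) and the Moser inequalities,
$$\|R_1\|_{L^2}\le C_N\big(1+\|(y,v,c)\|_{H^N}\big),\qquad\|R_2\|_{L^2}\le C_N\big(1+\|y\|_{H^N}\big).$$

Together with (6.5), this gives
$$\partial_T\hat v_i=D_i\hat c+\mathrm{Err},\qquad\partial_T\hat c=D_i\hat v_i+\mathrm{Err},\qquad\dot W=\hat v+O(\ell^{-1}|W|),$$
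where
$$|\mathrm{Err}|\le C\ell^{-1}\big(|\hat v|+|\hat c|+\ell^{-1}|W|\big)+C|R_1|+C\ell^{-1}|R_2|.$$
Here $C$ is independent of $N$. Set
$$\mathcal E^2=\sum_I\big(\|\hat v\|_{L^2}^2+\|\hat c\|_{L^2}^2\big)+\ell^{-2}\big(1+\|y\|_{H^N}^2\big).$$
The system is symmetric, and the coefficients of $D$ are $O(\eta)$ in $C^1$. So the boundary terms in the energy identity have a favourable sign, and
$$\dot{\mathcal E}\le(C\ell^{-1}+C_N)\mathcal E .$$
By (6.4), we conclude that $\|(y,v,c)\|_{H^N}\le C_N\ell^{-10C}$. The exponent is independent of $N$.

*Step 4: Conclusion.* Interpolate this bound with (6.3). If $N$ is large, then
$$\|(\dot v,\dot c)\|_{C^2}\lesssim\eta\big(1+\|(y,v,c)\|_{C^3}\big)^3\le C_N\,\eta\,\ell^{-1/2}.$$
By (6.4), $\int\ell^{-1/2}dT\lesssim1$. So the left side of (6.3) is at most $C_N\eta$, which closes the bootstrap for small $\eta$.

Thus (6.3) holds as long as $\ell>0$. The formula for the eigenvalues in Step 2 shows that $\ell\to0$ before $T=3/2$. Then $\inf c=\inf(c_0\det F)\to0$ on a compact part of $\mathcal M$, which is impossible. ∎

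### 6.3. Proof of Proposition 3.2

By Lemma 6.1, there is $z_1>0$ such that in $\Omega$,
$$r=t_*-t+O((t_*-t)^2),\qquad z=z_1s+O((t_*-t)^2).$$
Move the pinch point to the origin and dilate by $1/h$. As $h\to0$, the hypersurface converges smoothly on compact sets to the null hypersurface
$$\{|x|=-t,\ |z|<dz_1|t|\}.$$
On this hypersurface $v=-x/|x|$. Moreover,
$$c=\frac{\sin\beta}{|\cos\beta+\sin\theta|},\qquad\sin\beta=r^2|\gamma_s|,$$
so after dilation $c=O(h^2)$ with all derivatives.

Fix $\varrho\le\min(1/4,\,dz_1/2)$. For small $h$, the hypothesis of Lemma 6.2 holds on this part of $\mathcal U^-$ with $\eta/2$ in place of $\eta$. The relevant slice is compact, has $c>0$, and lies in the smooth domain of dependence of $\{t=t_0^-\}$. By (L2), the hypothesis persists for data sufficiently close in $|\cdot|_k$, where $k=N_-+3$, unless the solution has already become singular. In either case $t_{\max}<\infty$. ∎

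## 7. Stability of the Expanding Catenoid

In this section $n\ge2$ and $m=n-1$.

### 7.1. The Equation and a Tame Estimate

The map $(\tau,\xi)\mapsto(\tau+\tau_1,\ \xi_1+e^{-\tau_1}\xi)$ is induced by a Lorentz transformation preserving $\mathcal B$. We denote its inverse by $G_{\tau_1,\xi_1}$. These maps preserve the frame $D=(\partial_\tau,\partial_\chi,e^{-\tau}\partial_\xi)$, and $G_{\tau_1,0}=\Lambda_{e_n,\tau_1}$.

After dilation by $1/f$, the unit coordinate boxes of $\mathcal B$ have uniformly bounded geometry. Hence the normal graph of $\phi=fw$ solves (1.1) if and only if
$$\mathcal J\phi=f\,\mathcal N(\chi;w,Dw,D^2w).\tag{7.1}$$
Here $\mathcal N$ vanishes to second order, is affine in $D^2w$, and is smooth uniformly in $\chi$. The operator $\mathcal J$ is $f^2$ times the Jacobi operator:
$$\mathcal J=-\partial_\tau^2-m\partial_\tau+e^{-2\tau}\Delta_\xi-\mathcal H,\qquad\mathcal H=-f^{-m}\partial_\chi f^m\partial_\chi-n(n+1)f^{-2n}.$$

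We work on the shrinking balls $B_\tau=\{|\xi|\le10+2e^{-\tau}\}$, with the norms
$$[\phi]_k(\tau)=\sup_je^{|j|/4}\|(\phi,D\phi)(\tau)\|_{H^{k-1}(B_\tau\times[j-1,j+1])}.$$

**Lemma 7.1.** *There is $\Gamma\ge1$, depending only on $n$, and there are constants $c_k>0$, such that the following holds. As long as $\|(w,Dw)\|_{C^1}\le c_k$, a solution of (7.1) continues and satisfies*
$$[\phi]_k(\tau)\le C_ke^{\Gamma\tau}[\phi]_k(0).$$
*The same bound holds for solutions of $\mathcal J\phi=0$. Under the same smallness condition, $[\phi]_k(0)\le C_k\|\phi\|_k$. For $\tau_1\ge5$ and $|\xi_1|\le3$, the image of the solution under $G_{\tau_1,\xi_1}$ has $\|\cdot\|_k$ norm at most $C_ke^{(\Gamma+n)\tau_1}\|\phi\|_k$. This last bound also holds on the larger set $\{|\tau|\le2,\ |\xi|\le21\}$.*

*Proof.* The linear principal part has coefficients independent of $(\chi,\xi)$. Commute with $\partial_\chi$ and $\partial_\xi$, and use the energy estimate on
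$$\{\xi\in B_\tau,\ |\chi-j|\le1+2(\tau_1-\tau)\}.$$
The resulting norm $E_k\approx\|(w,Dw)\|_{H^{k-1}}$ satisfies
$$\dot E_k\le(C_0+C_kc_k)E_k+C_kE_{k-1},\qquad E_0=0,$$
with $C_0$ independent of $k$. Choose $c_k\le1/C_k$, decreasing in $k$. Induction gives $E_k(\tau)\le C_ke^{(C_0+2)\tau}E_k(0)$. The weights in the norms vary by a factor $O(e^{3\tau_1})$ on this region. This proves the first bound.

The bound on $[\phi]_k(0)$ follows by averaging the local energy estimate over initial times in $[-1,0]$. For the last bound, recover the $\tau$-derivatives from the equation. The change of variables does not enlarge derivatives, and its Jacobian is $e^{m\tau_1}$. ∎

### 7.2. Linear Decay modulo Translations

Let $\Pi=\{t+x^n=0,\ z=0\}$. For $c=(c^0,c',-c^0,0)\in\Pi$, the Jacobi field of the translation by $c$ is
$$c\cdot\nu=e^\tau f^{-n}(c'\cdot\xi-c^0).\tag{7.2}$$
Put $k_0=2n+6$.

**Lemma 7.2.** *Let $\mathcal J\phi=0$ and $[\phi]_{k_0}(0)\le1$. For $\tau_1\ge5$ and $|\xi_1|\le3$, there is $c\in\Pi$ with $|c|\lesssim1$ such that*
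$$|\phi-c\cdot\nu|\lesssim f^{-1/4}e^{-\tau_1/8}\qquad\text{for }|\tau-\tau_1|\le2,\quad|\xi-\xi_1|\le21e^{-\tau_1}.$$

*Proof.* The operator $\mathcal H$ is self-adjoint on $L^2(f^md\chi)$, and
$$f^{m/2}\mathcal Hf^{-m/2}=-\partial_\chi^2+\frac{m^2}4-\frac{n^2l(l+1)}{\cosh^2n\chi},\qquad l=\frac{n+1}{2n}<1.$$
This Pöschl–Teller operator has exactly one bound state, because its Darboux partner has the nonnegative potential $n^2l(1-l)/\cosh^2n\chi$. The bound state is $f^{-n}$, with $\mathcal Hf^{-n}=-nf^{-n}$. On its orthogonal complement, $\mathcal H\ge m^2/4$. Decompose
$$\phi=e^\tau b(\tau,\xi)f^{-n}+\phi^\perp .$$

*The bound state.* The coefficient $b$ solves
$$b_{\tau\tau}+(m+2)b_\tau=e^{-2\tau}\Delta_\xi b .$$
The energy $\int_{B_\tau}(b_\tau^2+e^{-2\tau}|\nabla b|^2)$ is $O(e^{-2\tau})$, and the same holds after commuting with $\partial_\xi$. Hence $b$ is bounded in $C^2_\xi$. The equation then gives $|b_\tau|\lesssim e^{-2\tau}$.

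On the region in the statement, $b$ therefore differs by $O(e^{-2\tau_1})$ from the first order Taylor polynomial of $b(\tau_1,\cdot)$ at $\xi_1$. Choose $c$ in (7.2) to match this polynomial. The remaining contribution to $\phi$ is $O(e^{-\tau_1}f^{-n})$.

*The remainder.* Fix a point $(\tau,\xi,\chi)$, and let $X=|\chi|+\tau+1$. Cut off the data outside $\{|\chi'|\le X\}$. This does not change $\phi$ at the chosen point. It changes $b$ by $O(e^{-5X/4})$, so it changes $\phi^\perp$ at that point by $O(e^{-X/4})$.

The truncated data have size $O(e^{(m/2-1/4)X})$ in Sobolev spaces based on $f^md\chi\,d\xi$. The function $\zeta=e^{m\tau/2}\phi^\perp$ solves
$$\zeta_{\tau\tau}=e^{-2\tau}\Delta_\xi\zeta-(\mathcal H-m^2/4)\zeta .$$
Its energy on $B_\tau\times\mathbb R$ is nonnegative and nonincreasing. Thus $\zeta$, $\partial_\chi\zeta$ and their $\xi$-derivatives grow at most linearly in $L^2$. Sobolev embedding gives
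$$|\phi^\perp|\lesssim\langle\tau\rangle e^{-m\tau/2}f^{-m/2}e^{(m/2-1/4)X}\lesssim\langle\tau\rangle e^{-\tau/4}f^{-1/4}.\qquad∎$$

### 7.3. The Iteration

Fix
$$\kappa=\frac1{20\Gamma},\qquad K=31(\Gamma+n),\qquad N_+\ge\frac{64k_0(K+1)}{\kappa}.$$

**Lemma 7.3.** *Let $\eta$ be small, and put $\tau_1=\kappa\log(1/\eta)$. Every $\eta$-patch over $\mathcal S$ extends to $\{0\le\tau\le\tau_1+4,\ \xi\in B_\tau\}$, with $\|\phi\|_{C^{n+2}}\le\eta^{1/2}$.*

*For each $|\xi_1|\le3$ there is $c\in\Pi$, with $|c|\le\eta^{3/4}$, such that after translating the extension by $-c$ and applying $G_{\tau_1,\xi_1}$, it contains an $e^{-\tau_1/16}\eta$-patch.*

*Proof.* By interpolation, $\|\phi\|_{k_0}\le\eta_1:=\eta^{1-\kappa/32}$. Since $e^{\Gamma\tau_1}=\eta^{-1/20}$, Lemma 7.1 with $k=k_0$ gives the extension and the $C^{n+2}$ bound.

By Duhamel's formula, $\phi$ differs from the linear solution with the same data by $O(f^{-1/4}e^{3\Gamma\tau_1}\eta_1^2)$. Apply Lemma 7.2 to this linear solution to obtain $c$, with $|c|\lesssim\eta_1$. After applying $G_{\tau_1,\xi_1}$, the translation vector $\tilde c$ has size $O(e^{\tau_1}\eta_1)$.

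Apply the implicit function theorem on the unit boxes, dilated by $1/f$. It shows that the translated hypersurface is the normal graph over $\mathcal S$ of a function
$$\tilde\phi=\phi-\tilde c\cdot\nu+O\big(f^{-1}e^{2\Gamma\tau_1}\eta_1^2\big).$$
Consequently,
$$\|\tilde\phi\|_0\lesssim e^{-\tau_1/8}\eta_1+e^{3\Gamma\tau_1}\eta_1^2\lesssim\eta^{1+3\kappa/32}\ll e^{-\tau_1/16}\eta .$$

The translate $\mathcal B-\tilde c$ is a normal graph over $\mathcal B$ of size $O(|\tilde c|f^{-n})$ in every $C^k$. So the tame estimate for composition, applied on each box, gives
$$\|\tilde\phi\|_{N_+}\lesssim e^{(\Gamma+n)\tau_1}\eta^{-K}+|\tilde c|\ll\big(e^{-\tau_1/16}\eta\big)^{-K}.$$
Here we used Lemma 7.1 with $k=N_+$, and $K>16(\Gamma+n)$. ∎

### 7.4. Proof of Proposition 3.3

Iterate Lemma 7.3, starting from the given patches and allowing every $\xi_1$ at each step. The patches of generation $k$ occur at boost $\tau^{(k)}\to\infty$, and their size is
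$$\eta^{(k)}=e^{-(\tau^{(k)}-\tau_0)/16}\eta .$$
By (L2), the parts of their extensions in $\{t<t_{\max}\}$ are contained in $\mathcal M$.

*The extensions cover the future.* A causal curve from the initial data can leave the given region only after crossing $\{\sigma=\tau_0+\frac12\}$. This set is covered by the cores of the initial patches.

In an extension, causal curves satisfy $|d\xi/d\tau|\le2e^{-\tau}$ and $|d\chi/d\tau|\le2$. So a curve starting in the core remains in the extension until $\tau=\tau_1+\frac12$. At that time its position $\xi_1$ satisfies $|\xi_1|\le3$, and it lies in the core of the next patch associated with $\xi_1$. Thus the given region and the extensions cover $\mathcal M$.

*Global existence.* Translations in $\Pi$ preserve $t+x^n$, and $G_{\tau_1,\xi_1}$ multiplies it by $e^{-\tau_1}$. Hence $t+r\gtrsim fe^{\tau^{(k)}}$ in generation $k$. A bounded region therefore meets only finitely many generations, and only bounded values of $\chi$. The Lorentz transformations involved are bounded, and the graphs are bounded in $C^{n+2}$. By (L1), $t_{\max}=\infty$.

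*The lower bound on $r$.* On $\Pi$, the map $G_{\tau_1,\xi_1}^{-1}$ fixes $x'=(x^1,\dots,x^{n-1})$. It sends $t-x^n$ to $e^{-\tau_1}(t-x^n)+2\xi_1\cdot x'$. So the accumulated translations are uniformly bounded in the original frame. Small normal graphs over $\mathcal B$ satisfy $r>t$, and therefore $r\ge t-C$ on all extensions. Since $t-r$ is nondecreasing along causal curves, this bound holds on all of $\mathcal M$.

*Convergence.* Fix $\omega$, and choose $\xi_1=0$ at every step. The translations then sum to a vector $c(\omega)$. Suppose $\tau^{(k)}+2\le\tau\le\tau^{(k+1)}+2$. In the frame $\Lambda_{\omega,\tau}$, both the graph function and the sum of the remaining translations are $O((\eta^{(k)})^{1/2})$. Finally,
$$(\eta^{(k)})^{1/2}\le(\eta^{(k+1)})^{1/3}\lesssim e^{-\tau/48}.\qquad∎$$

## 8. Expansion

We now prove Proposition 3.4. Throughout, the solution is $\mathcal U^+$. By symmetry we work in the upper half unless stated otherwise.

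### 8.1. Rough Bounds

The neck velocity is positive and increasing, and $r_s\ge0$ by Lemma 5.2. So $r\gtrsim\langle t\rangle$ for $t\ge0$. Since $z_s>0$, we also have $0\le z<S$.

Consider the incoming characteristic that starts at $t=0$ at radius $r_i$. Its initial $s$-value is $O(r_i^3)$, and $ds/dt=-r^2$. It therefore reaches the neck within time $O(r_i)$. Since $r\ge\max(r_i-t,\ c\langle t\rangle)$, it follows that
$$r\approx r_i\quad\text{along the characteristic, up to the neck.}\tag{8.1}$$
Along it, $\int\sin q\,dt\le S$ and $\underline Lp\le(p+\sin q)/r$. Initially $p\lesssim r_i^{-2}$. Hence $p\lesssim1/r$.

Put
$$V=\frac{t+r}2,\qquad U=\frac{t-r}2,\qquad A=\tan\frac p2,\qquad B=\tan\frac q2 .$$
Since $p+q<\pi$, we have $AB<1$. Along the neck, $dU/dt\lesssim t^{-2}$. Translate time so that $U\to0$ there. Then $|U|\lesssim1/V$ on the neck.

With $E=(1+AB)V/r$, equation (5.1) and the null conditions give
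$$U_v=A^2V_v,\qquad z_v=2AV_v,\qquad U_u=B^2V_u,\qquad z_u=-2BV_u,\tag{8.2}$$
$$V_{uv}=-\frac{2EV_uV_v}V,\qquad z_{uv}=-\frac{E(z_uV_v+z_vV_u)}V,\qquad U_{uv}=\frac{2EAB\,V_uV_v}V,\tag{8.3}$$
$$B_v=E(A+B)V_v/V.\tag{8.4}$$

Let $h$ be the second fundamental form. Then $h_{vv}=-t_v^2Lp$ and $h_{uu}=-t_u^2\underline Lq$. Set
$$H=rh_{vv}-2t_vz_v=-rt_v^2P .$$
Since $t_{uv}=-t_ut_v(\cos p+\cos q)/r$, equation (5.4) becomes
$$\partial_uH=\frac8r\,z_vV_uV_v(1-A^2B^2).\tag{8.5}$$

Fix a large time $t_1$. We call the future of the neck point $(t_1,0)$ the *interior*, and the rest of $\{t\ge t_1\}$ the *exterior*.

### 8.2. Exterior

**Lemma 8.1.** *In the upper exterior, with constants depending on $t_1$,*
$$A\lesssim V^{-2},\qquad B\gtrsim V\langle U\rangle,\qquad S-z\lesssim\frac{\log V}V,\tag{8.6}$$
$$|H|\lesssim\frac{V_v^2}{V^2},\qquad\frac{V^2|h_{vv}|}{V_v^2}+\frac{U^2|h_{uu}|}{U_u^2}\lesssim1.\tag{8.7}$$

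*Proof.* Here $V\approx r$. At $t=t_1$ the solution is exponentially close to $\mathcal C$ at infinity. So there $A\approx r^{-2}$ and $B\approx r^2$, while $P$ and $Q$ decay exponentially.

Consider the outgoing characteristic that starts at radius $r_o$. By (5.6), $r^2\sin p$ decreases along it, so $A\lesssim r^{-2}$. Then (8.2) gives $\langle U\rangle\approx r_o$. By (8.4), $B/r$ is nondecreasing, so $B\gtrsim rr_o$. Integrating $|dz|=2\,dU/B$ along incoming characteristics, and using (8.1), gives the bound on $S-z$.

By (8.1) and (8.3), $V_v$ changes by a bounded factor along incoming characteristics. So (8.5) gives the bound on $H$, and hence the bound on $h_{vv}$.

The reflection of (8.5) gives
$$|\partial_v(rt_u^2Q)|\lesssim U_u^2B^{-3}V_v/r .$$
Here $t_u\approx U_u$, and $U_u$ increases in $v$ by (8.3). Thus $r|Q|\lesssim r_o^{-6}$. Since $\underline Lq=Q+O(1/(rB))$, the bound on $h_{uu}$ follows. ∎

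### 8.3. Interior

Normalize the null coordinates by $u=v=V^3/2$ on the neck. The interior is then a quadrant $\{u,v\ge u_1\}$, and its upper half is $\{u\le v\}$.

We compare with $\lambda\mathcal B$, whose quantities carry a superscript $0$. On it we use the null coordinates $v=\frac{\lambda^3}{16}e^{3(\sigma+\chi)}$ and $u=\frac{\lambda^3}{16}e^{3(\sigma-\chi)}$. Then $E^0=1$, and
$$V^0=(u+v)^{1/3},\qquad U^0=-\frac{\lambda^2}{4^{4/3}}\Big(\frac1u+\frac1v\Big)^{1/3},\qquad z^0=\lambda Z\Big(\frac16\log\frac vu\Big).$$
For $u\le v$, each of $S-z^0$, $|uz^0_u|$ and $|vz^0_v|$ is comparable to $(u/v)^{1/3}$.

**Lemma 8.2.** *In the interior,*
$$V=V^0\big(1+O(V^{-2})\big),\qquad(V^3)_u=1+O(u^{-2/3}),\qquad(V^3)_v=1+O(v^{-2/3}),\tag{8.8}$$
$$|z-z^0|\lesssim\frac{\log^2V}V,\qquad u|(z-z^0)_u|\lesssim\frac{\log^2u}V,\qquad v|(z-z^0)_v|\lesssim\frac{\log^2v}V,\tag{8.9}$$
$$u^2|h_{uu}-h^0_{uu}|+v^2|h_{vv}-h_{vv}^0|\lesssim\frac{\log^2V}V.\tag{8.10}$$
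*In its upper half,*
$$\frac U{U^0}=1+O(u^{-1/4}),\qquad\frac{U_u}{U_u^0}=1+O(u^{-1/4}),\qquad v|U_v-U_v^0|\lesssim\frac{u^{1/3}\log^4v}v.\tag{8.11}$$

*Proof. Step 1: The function $V$.* Let $V_1=(2u)^{1/3}$ be the value of $V$ where the outgoing characteristic leaves the neck. There, $A=B\lesssim1/V_1$.

Since $r^2\sin p$ decreases, $A\lesssim V_1/V^2$. Then $|U|\lesssim1/V_1$ by (8.2). By (8.4),
$$\frac d{dV}\frac BV=\frac{EA+(E-1)B}{V^2},\qquad|E-1|\lesssim AB+\frac1{V_1V}.$$
Under the bootstrap hypothesis $B\le C_1V/V_1^2$, we have $\int|E-1|\,dV/V\lesssim C_1V_1^{-2}$. This is small if $t_1$ is large, so the bootstrap closes. Therefore
$$B\lesssim V/V_1^2,\qquad|E-1|\lesssim\frac1{V_1V}.\tag{8.12}$$

By (8.3),
$$\partial_v\log(V^3)_u=2(1-E)\frac{V_v}V,\qquad\partial_u\log(V^3)_v=2(1-E)\frac{V_u}V .$$
Both $(V^3)_u$ and $(V^3)_v$ equal $1$ on the neck. By (8.1), $V\approx v^{1/3}$ in the upper half. Integrating from the neck gives (8.8).

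*Step 2: The function $z$.* Let $w=Vz-V^0z^0$. By (8.3),
$$(Vz)_{uv}=(1-E)(z_uV_v+z_vV_u)-2EzV_uV_v/V .$$
Using (8.8) and (8.12), we obtain
$$w_{uv}+\frac{2w}{9(u+v)^2}=\mathcal R,\qquad|\mathcal R|\lesssim u^{-1}v^{-4/3}\quad\text{for }u\le v,\tag{8.13}$$
and symmetrically for $u\ge v$. In particular, $\mathcal R$ is integrable on the quadrant.

On $\{u=u_1\}$ we have $(Vz)_v=V_v(z+2AV)$. By (8.6) and the choice of $\lambda$, it follows that $|w_v|\lesssim v^{-1}\log v$ there. The symmetric bound holds on $\{v=u_1\}$.

The Riemann function of the operator in (8.13) is the Legendre function
$$P_{-1/3}\Big(1+\frac{2(u-u')(v-v')}{(u+v)(u'+v')}\Big);$$
see [CH, Chapter V]. For arguments at least $1$, Laplace's integral formula and Hölder's inequality give $0<P_{-1/3}\le P_{-1}^{1/3}=1$. Riemann's formula therefore bounds $|w|$ by its corner value, the variation of its boundary data, and $\iint|\mathcal R|$. Thus $|w|\lesssim\log^2(u+v)$.

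Integrating (8.13) once now gives $|vw_v|\lesssim\log^2v$ and $|uw_u|\lesssim\log^2u$. Together with (8.8), these bounds yield (8.9).

*Step 3: The function $U$.* By (8.2), $U_u=z_u^2/(4V_u)$ and $U_v=z_v^2/(4V_v)$. So (8.8) and (8.9) give the two derivative bounds in (8.11). Integrate them along the neck from infinity, where $U$ and $U^0$ both vanish. Then integrate in $v$. This gives the bound on $U$.

*Step 4: Curvature.* On $\{u=u_1\}$, both $H$ and $H^0$ are $O(v^{-2})$, by (8.7) and the explicit formulas. Subtract the two versions of (8.5). By (8.8), (8.9) and (8.12),
$$|\partial_u(H-H^0)|\lesssim v^{-1}V^{-6}\log^2v .$$
Hence $|H-H^0|\lesssim v^{-2}\log^2v$ on the whole quadrant. This gives the bound on $h_{vv}$ in (8.10). The bound on $h_{uu}$ follows by reflection. ∎

### 8.4. Proof of Proposition 3.4

Choose $u_2$ so large that (8.11) gives $-U\approx uU_u\approx u^{-1/3}$ for $u\ge u_2$. Apply Lemma 8.1 with the corresponding later time in place of $t_1$. In the enlarged exterior, $U\le-c<0$, since $U$ increases in $u$.

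At a point of the solution, set $\hat f=2\sqrt{V|U|}/\lambda$ and $e^{2\hat\sigma}=V/|U|$. Normalize by boosting the $(U,V)$-plane so that $V=|U|$, and then dilating by $1/\hat f$. In these frames the generating surface of $\lambda\mathcal B$ has uniformly bounded geometry.

We compare positions, tangent planes and second fundamental forms. The component $h_{uv}$ is determined by the first two through (5.1).

- *If $v^{1/2}\le u\le v$,* compare with the point of $\lambda\mathcal B$ that has the same $(u,v)$. By Lemma 8.2, all normalized differences are $O(v^{-1/8})$. Here $e^{\hat\sigma}\lesssim v^{1/3}$.
- *If $u_2\le u\le v^{1/2}$, or in the exterior,* Lemmas 8.1 and 8.2 bound the quantities
$$|z|,\qquad\frac{V|z_v|}{V_v},\qquad\frac{|Uz_u|}{U_u},\qquad\frac{V^2|h_{vv}|}{V_v^2},\qquad\frac{U^2|h_{uu}|}{U_u^2}.$$
So both surfaces are within $O(1/\hat f)$ of the plane $\{z=S\}$, to second order. Here $\hat f\gtrsim e^{\hat\sigma/3}$.

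For large $\hat\sigma$, the normal projection to $\lambda\mathcal B$ is therefore a local diffeomorphism. It is proper, so it covers a half-plane $\{\sigma\ge\sigma_0\}$. The covering has one sheet, because the points over $\chi=0$ are the neck points, along which $\hat\sigma$ increases.

After dilation by $\lambda^{-1}$, we obtain a graph function $\phi^+(\sigma,\chi)$ with
$$|\partial_{\sigma,\chi}^j(\phi^+/f)|\lesssim e^{-\sigma/4},\qquad j\le2.\tag{8.14}$$
The bounds on $z$ in (8.6) and (8.9) also give $|\phi^+|\lesssim f^{-3/4}$. Taking a geometric mean of the two bounds,
$$|\phi^+|\lesssim f^{-1/2}e^{-\sigma/28}.$$
Hence $\|\phi^+\|_0\lesssim e^{-\tau/28}$ at boost $\tau$.

It remains to bound the high norm. Start from a fixed large boost, at which $\|\phi^+\|_{N_+}$ is finite by (L3). In the coordinates $(\tau,\xi)$ of that patch, $\sigma$ has bounded derivatives. So (8.14) verifies the smallness hypothesis of Lemma 7.1 for all later times. That lemma gives $\|\phi^+\|_{N_+}\lesssim e^{(\Gamma+3)\tau}$ at boost $\tau$. Since $K=31(\Gamma+3)$, both bounds in Proposition 3.4 hold for large $\tau$. ∎
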